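# Spectral convergence of the Ulam method for almost every Anosov diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectrum of the matrices produced by the Ulam method for an Anosov diffeomorphism of a torus. The method is taken in its original form: no noise is added, the map is not replaced by an iterate, and the meshes are fixed in advance.

We prove that, for almost every $C^r$ Anosov diffeomorphism, these matrices have a spectral gap independent of the mesh. In an annulus around the unit circle, their eigenvalues and eigenspaces converge at a polynomial rate to the Ruelle resonances and resonant states. On the two-torus every finite $r\ge3$ is allowed. In general $r$ must exceed an explicit bound depending on the hyperbolicity rates.

This solves, for the outer part of the spectrum, a problem of Blank, Keller and Liverani. The words "almost every" cannot be dropped: for the cat map the Ulam eigenvalues accumulate on the whole unit circle.

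## 1. Introduction

The speed at which a chaotic system forgets its initial distribution is governed by the isolated eigenvalues of its transfer operator, the *Ruelle resonances*. In applications they are commonly computed by the Ulam method [U]. One cuts the phase space into cells $x,y,\dots$ and diagonalizes the stochastic matrix
$$U(x,y)=\frac{\operatorname{Leb}(x\cap T^{-1}y)}{\operatorname{Leb}(x)}.\tag{1.1}$$
It is therefore important to know whether the large eigenvalues of this matrix come from the dynamics or from the mesh.

**What is known about the Ulam spectrum.** For large classes of piecewise expanding interval maps the answer is positive. The discretized operators satisfy a uniform Lasota–Yorke inequality, and this gives the convergence of the invariant density [Li] and of the isolated spectrum [BK, KL].

For hyperbolic maps, the available theorems modify the method. They use Markov partitions [F], add noise on a scale much larger than the cells [DJ, BKL], or replace the cells by Fourier modes [CF]. Blank and Keller [BK] found persistent spurious eigenvalues for the cat map on square grids. Blank, Keller and Liverani [BKL] listed the pure Ulam scheme among their open questions. They also asked whether large spurious eigenvalues are an "arithmetic artifact" of linear automorphisms or a common feature of hyperbolic maps. Numerical experiments suggest that nonlinear maps behave better [YYSL]. As far as we know, for nonlinear Anosov maps on ordinary grids it had not been proved that the spectral gap stays open as the grid is refined.

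**Averaged operators and the present paper.** We perturb the map by a random series of small bumps and average the Ulam matrix over the bumps of one intermediate scale. The average is a coarse operator: it describes the map with smooth noise much larger than the cells, and its spectrum is controlled by the results of Gouëzel and Liverani [GL].

We compare the fine operator with the coarse one through a telescoping sum, as in the coarse-fine strategy of Galatolo, Monge, Nisoli and Poloni [GMNP, Section 4]. There the terms of the sum are bounded by a Lasota–Yorke inequality shared by the two operators. No such inequality is available here. We show instead that, after $O(\log N)$ steps on a mesh of size $1/N$, all rows of the Ulam matrix are essentially dominated by one measure. This allows a step in the middle of a long product to be replaced by its average.

Mixing estimates and spectral gaps are known for sparse Markov chains whose connections are randomized at each state [BCS, BQZ, Co]. In our case the randomness is smooth, and each random variable moves polynomially many cells together.

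**Structure of the paper and main results.** Section 2 contains the assumptions and the main result, Theorem 2.4. In Section 3 we show that an Ulam chain cannot concentrate in a small ball. Section 4 compares the fine and the coarse operator, and Section 5 describes the spectrum of the latter. The main theorem is proved in Section 6. Section 7 treats the cat map and shows that the annulus in the theorem can contain resonances other than $1$. Section 8 discusses the limits of the result.

**Notation 1.1.** Matrices act on row vectors, and $\|A\|$ is the largest $\ell^1$ norm of a row of $A$. We identify a row vector with the step function having those masses on the cells. Then (1.1) becomes the operator $PLP$ on $L^1$, where $L$ is the transfer operator and $P$ averages over cells. Under this identification $\|\cdot\|$ is the $L^1$ operator norm, and the order of products is reversed. We write $e(t)=e^{2\pi it}$ and $e_\xi(x)=e(\xi\cdot x)$.

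## 2. The setting and the main theorem

Fix integers $d\ge2$ and $r\ge3$, and put $s=r+1$.

**Assumptions on the meshes 2.1.** There is $\sigma\in(0,1)$ such that, for each large $N$, the torus $\mathbb T^d$ is partitioned into convex cells which contain a ball of radius $\sigma/N$ and have diameter at most $h=1/(\sigma N)$.

The standard cubic grids are an example. We write $U_N$ for the matrix (1.1). We mark one point in each cell and measure distances between cells by their marked points.

We call $\lambda>1$ a *hyperbolicity rate* of an Anosov diffeomorphism $T$ if $\|DT^n|_{E^s}\|$ and $\|DT^{-n}|_{E^u}\|$ are uniformly $o(\lambda^{-n})$.

**Assumptions on the map 2.2.** $T_0$ is an Anosov diffeomorphism of $\mathbb T^d$ with hyperbolicity rate $\lambda$, and either $\dim E^u=1$ or $\sup\|DT_0\|<\lambda^{r-2}$.

The last condition always holds when $d=2$. In any dimension it holds once $r$ is large enough.

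Let $\psi:\mathbb R^d\to[0,1]$ be smooth, supported in $(-1,1)^d$ and equal to $1$ near $[-\frac12,\frac12]^d$. Let $\omega_{\ell,p}\in\mathbb R^d$ be independent, with a common smooth density $g$ supported in the unit ball. The random series
$$v(x)=\sum_{\ell\ge3}2^{-\ell s}\sum_{p\in2^{-\ell}\mathbb Z^d/\mathbb Z^d}\omega_{\ell,p}\,\psi\big(2^\ell(x-p)\big)$$
has a compactly supported law in $C^r(\mathbb T^d,\mathbb R^d)$.

**Definition 2.3.** A property holds for *almost every* $C^r$ map in an open set $\mathcal N$ if, for every $C^r$ map $T_*:\mathbb T^d\to\mathbb T^d$, the probability that $T_*+v$ lies in $\mathcal N$ and fails the property is zero.

This is the notion of prevalence of Hunt, Sauer and Yorke [HSY], with an explicit transverse measure. Such a property holds on a $C^r$-dense set of $C^r$ maps in $\mathcal N$.

Let $T$ be a $C^3$ Anosov diffeomorphism of $\mathbb T^d$ with rate $\lambda$. We use the spaces $\mathcal B=\mathcal B^{1,1/2}$ and $\mathcal B_w=\mathcal B^{0,3/2}$ and the following facts from [GL, Sections 2–4].

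- There are continuous injections $C^2\subset\mathcal B\subset(C^1)^*$ and $\mathcal B\subset\mathcal B_w\subset(C^2)^*$.
- Smooth functions are dense in $\mathcal B$, and multiplication by $u$ has norm $O(\|u\|_{C^2})$ on $\mathcal B$.
- $L$ is power bounded on $\mathcal B$, with essential spectral radius at most $\lambda^{-1/2}$.
- Since $T$ is transitive [KH, Section 18.6], the eigenvalue $1$ is simple and is the only one on the unit circle.

The eigenvalues of modulus greater than $\lambda^{-1/2}$ are the *resonances*. Their generalized eigenvectors are the *resonant states*.

**Theorem 2.4.** *Under Assumptions 2.1 and 2.2 there are a $C^1$ neighbourhood $\mathcal N$ of $T_0$ and a number $\rho_0<1$ such that almost every $C^r$ map $T\in\mathcal N$ has the following property. If $\rho\in(\rho_0,1)$ is not the modulus of a resonance of $T$, there are $c,C>0$ such that, for all large $N$:*

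1. *$U_N$ has a unique stationary probability $\pi_N$, and*
$$\max_x\|U_N^n(x,\cdot)-\pi_N\|_{\ell^1}\le e^{-cn}\qquad\text{for all }n\ge C\log N.$$
*In particular, the eigenvalue $1$ is simple and all other eigenvalues have modulus at most $e^{-c}$.*
2. *The eigenvalues of $U_N$ in $\{|z|>\rho\}$ and the resonances of $T$ in $\{|z|>\rho\}$, listed with algebraic multiplicity, can be paired so that paired numbers differ by at most $N^{-c}$.*
3. *If $f$ is a resonant state for a resonance $z$ with $|z|>\rho$, there are step functions $f_N$, in the sum of the generalized eigenspaces paired with $z$, such that $\|f_N-f\|_{H^{-d-2}}=O(N^{-c})$.*

Countably many such neighbourhoods cover all maps satisfying Assumptions 2.2. The conclusions therefore hold, with $\rho_0$ depending on the map, for almost every $C^r$ Anosov diffeomorphism of $\mathbb T^2$. The order $\log N$ in (1) is optimal, because a chain started in one cell is confined to a small ball at each of its first $c\log N$ steps.

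### 2.1. The hyperbolicity constants

Put $\theta=1/\lambda$. Fix $\Lambda>\sup\|DT_0\|$, with $\Lambda\theta^{r-2}<1$ if $\dim E^u>1$. We choose an open $\mathcal N$ so small that its elements are Anosov with rate $\lambda$, satisfy $\|DT\|\le\Lambda$, and have common invariant cone fields.

For a sequence $(T_k)$ in $\mathcal N$, lifted to $\mathbb R^d$, write $T_{k,l}=T_l\circ\dots\circ T_{k+1}$. An $\eta$-pseudo-orbit is a sequence with $|x_k-T_kx_{k-1}|\le\eta$. We use the following standard consequences of the cone conditions (see [KH, Chapters 6 and 18]). There are $C_0,\varepsilon_0>0$ such that, for all such sequences and all $\eta\le\varepsilon_0$:

**(H1)** Every $\eta$-pseudo-orbit stays within $C_0\eta$ of an orbit.

**(H2)** If two $\eta$-pseudo-orbits are $\varepsilon_0$-close at all times $l\in[k,j]$, then
$$|x_l-x_l'|\le C_0\big(\theta^{l-k}|x_k-x'_k|+\theta^{j-l}|x_j-x'_j|+\eta\big).$$

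**(H3)** A ball $B$ of radius $R$ satisfies $\operatorname{diam}T_{k,j}B\ge C_0^{-1}\min(\varepsilon_0,\theta^{k-j}R)$.

### 2.2. One level of the perturbation

Given $N$, let $\delta=2^{-\ell}$ be the smallest dyadic number with $\delta^s\ge N^{-1/2}$. Put
$$a=\delta^s\asymp N^{-1/2},\qquad\varepsilon=\delta^{1/2}\asymp N^{-1/(4s)}.$$
Thus $h\ll a\ll\delta^2\ll\delta\ll\varepsilon$. We freeze all levels of $v$ except this one. The map $T_*+v$ then has the form
$$T_\omega=F+a\sum_{p\in\delta\mathbb Z^d/\mathbb Z^d}\omega_p\psi_p,\qquad\psi_p(x)=\psi\big((x-p)/\delta\big).$$
Let $U=U_\omega$ be its Ulam matrix, and let $S=\mathbb E\,U_\omega$.

**Assumptions on the family 2.5.** For every choice of the $\omega_p$ in the closed unit ball, $T_\omega$ belongs to $\mathcal N$ and its derivatives of orders $1,\dots,r$ are bounded by a constant $D_*$.

These assumptions are in force in Sections 3 and 4, where $N$ is always large in terms of $D_*$. A constant is *structural* if it depends only on $d,r,\sigma$ and the constants of Section 2.1. Unnumbered constants $C$ may also depend on $D_*$. An event has *overwhelming probability* if its complement has probability $O(N^{-A})$ for every $A$, uniformly in $F$.

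## 3. Non-concentration estimates

Let $\mathcal U$ be the closed convex hull of the matrices $U_\omega$, and let $m_0=\lceil2\log N/\log\lambda\rceil$. The next result uses no randomness of $\omega$.

**Proposition 3.1.** *There is a structural $\kappa\in(0,1)$ with the following property. Let $(x_t)$ be a Markov chain on the cells, with any initial law and any sequence of transition matrices from $\mathcal U$. For all $j\ge m_0$, $0\le i<j$ and $y\in\mathbb T^d$,*
$$\Pr\big(d(x_j,y)\le\varepsilon\big)\le N^{-\kappa},\qquad\Pr\big(d(x_j,x_i)\le\varepsilon\big)\le N^{-\kappa}.$$

The proof needs some control of long compositions on balls of the size of a cell. Let $(T_k)$ be any sequence of maps of the form $T_\omega$. We call a ball *small* if its radius lies in $[\sigma^2h,2\Lambda h]$.

**Lemma 3.2.** *Let $B$ be a small ball of radius $R$ with $\operatorname{diam}T_{k,j}B\le\varepsilon^{2/3}$. For $k\le i\le j$,*
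$$\operatorname{diam}T_{k,i}B\le C_0\big(2R+\theta^{j-i}\operatorname{diam}T_{k,j}B\big),\tag{3.1}$$
*and on $B$ the map $T_{k,i}$ is within $\varepsilon$ of a polynomial map whose degree is bounded by a structural constant.*

*Proof.* Let a ball grow from the centre of $B$. As long as all its images have diameter at most $\varepsilon_0$, (H2) bounds these diameters by the right-hand side of (3.1), which is less than $\varepsilon_0$. By continuity, (3.1) holds for $B$.

Suppose first that $\dim E^u=1$. Along any orbit, the norm of $A_{k,l}=DT_{k,l}$ is comparable to its expansion along the unstable line. Hence
$$\|A_{l,i}\|\,\|A_{k,l-1}\|\le C\|A_{k,i}\|,\qquad\sum_{l=k}^i\|A_{k,l}\|\le C\|A_{k,i}\|.$$
The chain rule gives $D^2T_{k,i}=\sum_lA_{l,i}D^2T_l(A_{k,l-1}\cdot,A_{k,l-1}\cdot)$. It follows that $\|D^2T_{k,i}\|\le C\|DT_{k,i}\|^2$ at every point.

Let $M$ be the norm of $DT_{k,i}$ at the centre of $B$, and let $R'=\min(R,c/M)$ with $c$ small. On the concentric ball of radius $R'$ we have $\|DT_{k,i}\|\le2M$. There $T_{k,i}$ differs from its tangent map by at most $C(MR')^2\le MR'/2$, so the image has diameter at least $MR'$. By (3.1), $MR'\le C\varepsilon^{2/3}$. Thus $R'=R$, and the error is $O(\varepsilon^{4/3})$.

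Suppose now that $\Lambda\theta^{r-2}<1$. Choose $\beta\in(0,1)$ with $\Lambda(\Lambda^\beta\theta)^r\le\theta^2$, and define the real number $j^*$ by $\theta^{j^*-j}=\varepsilon^{2/3}$. By (H3), $R\le C_0\theta^{j^*-k}$. Together with (3.1), this gives
$$\operatorname{diam}T_{k,l}B\le C\theta^{j^*-l}\quad(k\le l\le j),\qquad j^*-k\le7s\,(j^*-j).$$
Cut $[k,i]$ into stages by $l_0=k$ and $l_{n+1}=\min(i,\,l_n+\lceil\beta(j^*-l_n)\rceil)$. The second inequality bounds the number of stages by a structural constant.

Replace each $T_{l_n,l_{n+1}}$ by its Taylor polynomial of degree $r-1$ at the image of the centre of $B$. By the chain rule and induction on the number of factors, its $r$-th derivative is $O(\Lambda^{r(l_{n+1}-l_n)})$. At distance $O(\theta^{j^*-l_n})$ from the base point, the Taylor error is therefore $O((\Lambda^\beta\theta)^{r(j^*-l_n)})$. The remaining maps amplify it by at most $\Lambda^{j^*-l_n}$, so it contributes $O(\theta^{2(j^*-l_n)})$.

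By induction, the accumulated error at time $l_n$ is $O(\theta^{2(j^*-l_n)})=o(\theta^{j^*-l_n})$. Hence the approximate points stay where the Taylor estimate applies. The final error is again $O(\varepsilon^{4/3})$. ∎

For polynomials of bounded degree, the oscillations on two nested small balls are comparable. The Lipschitz constant on a small ball is at most a constant times the oscillation divided by $h$. Both facts follow from the equivalence of norms in finite dimension, and the constants are structural.

**Corollary 3.3.** *There is a structural $C_1\ge1$ such that, if $B'\subset B$ are small balls and $\operatorname{diam}T_{k,j}B'\le\varepsilon^{3/4}$, then*
$$\operatorname{diam}T_{k,j}B\le C_1(\operatorname{diam}T_{k,j}B'+\varepsilon).$$

*Proof.* Join $B'$ to $B$ by a continuous increasing family of balls. While the image has diameter at most $\varepsilon^{2/3}$, Lemma 3.2 gives the stated bound. That bound is less than $\varepsilon^{2/3}$, so it persists up to $B$. ∎

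*Proof of Proposition 3.1.* The law of the chain is affine in each transition matrix, so we may assume that these are Ulam matrices of maps $T_k$ of the family. Let $X_0$ be uniform in $x_0$, and let $X_k$ be uniform in the cell containing $Y_k=T_kX_{k-1}$. The cells of the $X_k$ form the given chain, and $(X_k)$ is an $h$-pseudo-orbit.

Fix a structural $\ell_0$ with $C_0\theta^{\ell_0}\le1/4$. It suffices to bound the probability of an event $\mathcal E$ of one of the forms
$$d(X_j,y)\le\varepsilon^{15/16},\qquad\text{or}\qquad d(X_j,X_i)\le\varepsilon^{15/16}\ \text{ with }j-i\ge\ell_0.$$
Indeed, $(X_k)$ is a $\delta^2$-pseudo-orbit of $F$. If $j-i<\ell_0$ and $d(X_j,X_i)\le2\varepsilon$, it follows that $d(X_{i+\ell_0(j-i)},X_i)\le C\varepsilon$.

*Step 1: every trajectory has many active times.* For $1\le k\le j$ put $\Delta_k=\operatorname{diam}T_{k,j}B(Y_k,h)$. Call $k$ *active* if $\varepsilon^{7/8}\le\Delta_k\le\varepsilon^{3/4}$. Whether $k$ is active is determined by $X_{k-1}$.

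We have $\Delta_j=2h$, and $\Delta_1\ge\varepsilon_0/C_0$ by (H3). Also $T_{k+1}B(Y_k,h)\subset B(Y_{k+1},2\Lambda h)$. By Corollary 3.3,
$$\Delta_k\le C_1(\Delta_{k+1}+\varepsilon)\qquad\text{whenever }\Delta_{k+1}\le\varepsilon^{3/4}.$$
Hence the last time with $\Delta_k>\varepsilon^{3/4}$ is followed by at least $c_1\log N$ active times, where $c_1>0$ is structural.

*Step 2: each active time gives a chance to avoid $\mathcal E$.* Condition on $X_0,\dots,X_{k-1}$, with $k$ active. For an event of the first form put $\Phi=T_{k,j}-y$. For one of the second form put $\Phi=T_{k,j}-X_i$ if $i<k$, and $\Phi=T_{k,j}-T_{k,i}$ if $i\ge k$.

By (3.1), the oscillation of $\Phi$ on $B(Y_k,h)$ is at least $\Delta_k/2$. By Corollary 3.3 and Lemma 3.2, its oscillation on $B(Y_k,2h)$ is at most a structural multiple of $\Delta_k$, and there $\Phi$ is within $2\varepsilon=o(\Delta_k)$ of a polynomial of bounded degree. The cell of $Y_k$ contains a small ball. The two facts about polynomials therefore give a point $x'$ in this cell and structural constants $c_2,\eta\in(0,1)$ such that
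$$\operatorname{dist}(\Phi(z),\mathbb Z^d)\ge c_2\Delta_k\qquad\text{for all }z\in B(x',\eta h).\tag{3.2}$$

Choose structural $k_0$ and $\eta'>0$ with $\eta'+C_0(2C_0\theta^{k_0}+\eta')<\eta$. Consider the event
$$|X_k-x'|\le\eta'h,\qquad|X_l-Y_l|\le\eta'h\quad(k<l\le k+k_0).\tag{3.3}$$
A convex cell contains its homothetic copy of ratio $\eta'$ about any of its points. So (3.3) has conditional probability at least $p_0=(\eta')^{d(k_0+1)}$.

Suppose that (3.3) occurs. Extend $(X_l)_{l\ge k}$ backwards for $k_0$ steps by an exact orbit, and shadow the result by an orbit $(z_l)$, using (H1). Applying (H2) on $[k-k_0,k+k_0]$ gives $z_k\in B(x',\eta h)$. By (3.2), the distance in the definition of $\mathcal E$ is at least $c_2\varepsilon^{7/8}-2C_0h$. Thus $\mathcal E$ does not occur.

Finally, apply Step 2 at successive active times more than $k_0$ apart. This gives $\Pr(\mathcal E)\le(1-p_0)^{c_1\log N/(k_0+1)}$. ∎

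## 4. Comparing the fine operator with the coarse one

Put $n_1=\lceil3(d+3)\log N/\log\lambda\rceil$ and
$$m_1=3dn_1,\qquad m_2=\lceil2d/\kappa\rceil(m_0+m_1),\qquad m=m_0+m_2.$$
Each of these numbers is at most a structural multiple of $\log N$. We need one property of $S$, which will be verified in Section 5.

**Assumptions on the average 4.1.** The vector $R_0(y)=\max_xS^{m_1}(x,y)$ has total mass at most $\log N$.

**Theorem 4.2.** *Suppose that Assumptions 2.5 and 4.1 hold, and put $c_0=\kappa/7$. Let $\varphi$ be a column vector, independent of $\omega$, with $\|\varphi\|_\infty\le1$. With overwhelming probability, uniformly in $\varphi$, we have for all $0\le j\le\log^2N$*
$$\|U^{2m+j}-U^mS^jU^m\|\le N^{-c_0},\qquad\|S^m(U^j-S^j)\varphi\|_\infty\le N^{-c_0}.$$

We first describe how $U$ depends on $\omega$. The row $U(x,\cdot)$ depends only on the variables indexed by
$$I(x)=\{p:|p-x|_\infty\le2\delta\}.$$
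Give each index $p$ one of $8^d$ colours, according to its class modulo $8\delta$. The elements of $I(x)$ have distinct colours.

For a set $J$ of colours, let $U^{[J]}$ be the average of $U$ over the variables with colours in $J$. We call these matrices *letters*. They include $U$ and $S$. For any set $\Sigma$ of indices, each row of $\mathbb E[U\mid\omega_\Sigma]$ is the corresponding row of some letter.

### 4.1. A common bound for the rows

**Definition 4.3.** A nonnegative matrix is *flat* if it can be written as $M+E$, with $M,E\ge0$ and $\|E\|\le N^{-\kappa/2}$, in such a way that some positive probability vector $R$ satisfies
$$\sum_y\frac{M(x,y)^2}{R(y)}\le N^{\kappa/10}\qquad\text{for every }x.$$

A nonnegative matrix that is entrywise smaller than a flat matrix is flat.

**Proposition 4.4.** *With overwhelming probability, $U^m$ is flat.*

The proof conditions on the variables seen by one trajectory, as in size-biasing arguments for branching processes. A *path* is a sequence of cells $\gamma=(\gamma_0,\dots,\gamma_n)$ with $d(\gamma_{t+1},F\gamma_t)\le\delta^2$. Every trajectory of a chain with matrices in $\mathcal U$ is a path. Put
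$$W(\gamma)=\prod_{t<n}U(\gamma_t,\gamma_{t+1}),\qquad I^+(\gamma)=\{p:|p-\gamma_t|_\infty\le3\delta\text{ for some }t\}.$$
Let $b=\lfloor\log(1/\delta)/(4\log\Lambda)\rfloor$. A path of $m_2$ steps is *separated* if it can be continued to a path of $m_2+b$ steps whose cells are at mutual distances greater than $\varepsilon$. For a separated $\gamma$ define
$$Z(\gamma)=N^{-d}+\sum_{\gamma'}\mathbb E\big[W(\gamma')\mid\omega_{I^+(\gamma)}\big],$$
where $\gamma'$ runs over the separated paths with the same first and last cells as $\gamma$.

**Lemma 4.5.** *For every $\omega$ there is a positive vector $R_\omega$, of total mass at most $(\log N)^C$, such that $Z(\gamma)\le R_\omega(\gamma_{m_2})$ for all separated $\gamma$.*

*Proof.* Fix $\gamma$, and let $H=\mathbb E[U\mid\omega_{I^+(\gamma)}]\in\mathcal U$. For a separated $\gamma'$ the sets $I(\gamma'_t)$ are disjoint. Hence
$$\mathbb E[W(\gamma')\mid\omega_{I^+(\gamma)}]=\prod_{t<m_2}H(\gamma'_t,\gamma'_{t+1}).$$
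Call a time $t<m_2$ *outside* if $I(\gamma'_t)\cap I^+(\gamma)=\emptyset$, and *inside* if $I(\gamma_t')\subset I^+(\gamma)$. The row $H(\gamma'_t,\cdot)$ is the row of $S$ at an outside time, of $U$ at an inside time, and of some letter at any other time. In this way $\gamma'$ determines a word of $m_2$ letters.

We claim that these words belong to a family $\mathcal W$ of at most $(\log N)^C$ words, independent of $\gamma$. Cut $[0,m_2)$ into a bounded number of blocks of length at most $b$. In a block that is not entirely outside, let $t_1\le t_2$ be the first and last times that are not outside. There are $k_1,k_2\le m_2$ with $|\gamma'_{t_i}-\gamma_{k_i}|_\infty\le5\delta$ for $i=1,2$. Using the continuation of $\gamma$, we have
$$d(\gamma'_{t_1+u},\gamma_{k_1+u})\le C\Lambda^b\delta\le C\delta^{3/4}\qquad(0\le u\le t_2-t_1).$$
Since $\gamma$ is separated, this forces $k_2=k_1+t_2-t_1$. By (H2), the same distance is at most $\delta$ unless $u$ is within a bounded distance of $0$ or of $t_2-t_1$.

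So the word of the block equals $S$ before $t_1$ and after $t_2$. Between these times it equals $U$, apart from a bounded number of letters at each end. There are $O(b^2)$ such words for each block, which proves the claim.

Consider first the paths $\gamma'$ having $m_1$ consecutive outside times. Their words have the form $w=w'S^{m_1}w''$, and we fix one such factorization for each word. Read as a matrix product, $w$ bounds the total contribution of the paths with that word. Moreover,
$$w(\gamma_0,\gamma_{m_2})\le(R_0w'')(\gamma_{m_2}).$$

For the other paths, apply Proposition 3.1 to the chain with matrix $H$. In a stretch of $m_0+m_1$ times, the last $m_1$ are all outside, except with probability at most $m_1(m_2+1)N^{-\kappa}\le N^{-\kappa/2}$. This holds from every starting cell, and there are $\lceil2d/\kappa\rceil$ consecutive stretches. These paths therefore contribute at most $N^{-d}$.

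We may thus take $R_\omega=2N^{-d}+\sum_wR_0w''$, summing over the words of $\mathcal W$ that contain $S^{m_1}$. Each $w''$ is stochastic and there are $O(N^d)$ cells, so the total mass is as stated. ∎

The lemma gives a bound in expectation. To make it hold for all starting cells at once, we use a conditional form of the deletion method of Rödl and Ruciński (see [JR]).

*Proof of Proposition 4.4.* Fix a cell $x$. Consider triples $\tau=(\alpha,\gamma,\gamma')$, where $\alpha$ is a path of $m_0$ steps from $x$, and $\gamma,\gamma'$ are separated paths from the last cell of $\alpha$ to a common cell. Let $\alpha^-$ be $\alpha$ without its last cell. The weight
$$Y_\tau=\frac{W(\alpha)W(\gamma)W(\gamma')}{Z(\gamma)}$$
depends only on the variables indexed by $I_\tau=I^+(\alpha^-)\cup I^+(\gamma)\cup I^+(\gamma')$. This set has $O(\log N)$ elements.

For a set $\Sigma$ of indices, say that $\tau$ *avoids* $\Sigma$ if $I^+(\gamma)\cup I^+(\gamma')$ is disjoint from $\Sigma\cup I^+(\alpha^-)$. The initial path $\alpha$ is allowed to meet $\Sigma$. Let $Y(\Sigma)$ be the sum of $Y_\tau$ over the triples avoiding $\Sigma$.

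For such a triple, $W(\gamma)W(\gamma')/Z(\gamma)$ is independent of the pair $(\omega_\Sigma,W(\alpha))$. Also, $W(\gamma)$ and $Z(\gamma)$ are functions of $\omega_{I^+(\gamma)}$. The definition of $Z$ then gives
$$\mathbb E[Y(\Sigma)\mid\omega_\Sigma]\le\sum_\alpha\mathbb E[W(\alpha)\mid\omega_\Sigma]\sum_{\gamma:\,\gamma_0=\alpha_{m_0}}\mathbb E\,W(\gamma)\le1.\tag{4.1}$$

Let $n=\lceil\log^2N\rceil$. Sum $Y_{\tau_1}\cdots Y_{\tau_n}$ over all sequences in which each $\tau_i$ avoids $\bigcup_{l<i}I_{\tau_l}$. Applying (4.1) repeatedly, starting from the last factor, shows that this sum has expectation at most $1$. If $Y(\Sigma)>2$ for every $\Sigma$ with at most $C\log^3N$ elements, the same sum exceeds $2^n$. Hence, except with probability $2^{-n}$, there is $\Sigma$ such that
$$|\Sigma|\le C\log^3N,\qquad Y(\Sigma)\le2.$$
With overwhelming probability this holds for all $x$.

Fix such $\omega$, $x$ and $\Sigma$. Let $M_\alpha(y)$ be the sum of $W(\gamma)$ over the separated paths from $\alpha_{m_0}$ to $y$ for which $I^+(\gamma)$ is disjoint from $\Sigma\cup I^+(\alpha^-)$. Put
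$$M(x,y)=\sum_\alpha W(\alpha)M_\alpha(y)\le U^m(x,y).$$
Since $\sum_\alpha W(\alpha)=1$, Jensen's inequality and Lemma 4.5 give
$$\sum_y\frac{M(x,y)^2}{R_\omega(y)}\le\sum_\alpha W(\alpha)\sum_y\frac{M_\alpha(y)^2}{R_\omega(y)}\le Y(\Sigma)\le2.$$

It remains to bound the missing mass. Run the chain $U$ from $x$ for $m+b$ steps. Its first $m$ steps are counted in $M$ unless, at some time $t\ge m_0$, it comes within $\varepsilon$ of an earlier position or of a point of $\Sigma$. Proposition 3.1 holds for each fixed $\omega$, and bounds this probability by $(\log N)^CN^{-\kappa}$. Normalizing $R_\omega$ completes the proof. ∎

### 4.2. Averaging one step

We use Pinelis' inequality [P, Theorem 3.5]. If $\zeta_i$ are independent centred vectors in a Hilbert space, with $\|\zeta_i\|\le b_i$, then
$$\Pr\Big(\Big\|\sum\zeta_i\Big\|\ge t\Big)\le2\exp\Big(-\frac{t^2}{2\sum b_i^2}\Big).\tag{4.2}$$

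*Proof of Theorem 4.2.* We have
$$U^j-S^j=\sum_{i<j}S^i(U-S)U^{j-1-i}.$$
For the first estimate it is therefore enough to fix $x$ and $i\le\log^2N$, put $\nu=(U^mS^i)(x,\cdot)$, and prove that with overwhelming probability
$$\|\nu(U-S)U^m\|_{\ell^1}\le CN^{-\kappa/6}\log^2N.\tag{4.3}$$

Group the cells into *patches*, according to the cube $p+[0,\delta)^d$ containing their marked points. Give each patch the colour of $p$. For a set $\Gamma$ of cells, write $I(\Gamma)=\bigcup_{z\in\Gamma}I(z)$, and let $1_\Gamma$ be the diagonal matrix of its indicator. Distinct patches $G$ of one colour have disjoint sets $I(G)$. It suffices to prove (4.3) with $\nu$ restricted to the patches of one colour.

Select each of these patches independently with probability $u=N^{-\kappa/6}$, and let $\Gamma$ be the union of the selected patches. The vector to be estimated is
$$u^{-1}\,\mathbb E_\Gamma\big[\nu1_\Gamma(U-S)U^m\big].\tag{4.4}$$
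Let $\widetilde U$ be obtained from $U$ by setting to zero all rows $z$ with $I(z)\cap I(\Gamma)\ne\emptyset$. Put
$$\widetilde\nu=(\widetilde U^mS^i)(x,\cdot),\qquad\Psi_\Gamma=\widetilde\nu1_\Gamma(U-S)\widetilde U^m.$$

We first compare $\Psi_\Gamma$ with the vector in brackets in (4.4). Treat the middle factors $U$ and $S$ separately. In each case, a discarded trajectory has $x_{m+i}\in\Gamma$ and $I(x_t)\cap I(\Gamma)\ne\emptyset$ for some $t\ne m+i$. For a fixed trajectory and a fixed $t$, this has $\Gamma$-probability at most $u$. If $d(x_t,x_{m+i})>\varepsilon$, two different patches must be selected, and the probability is at most $Cu^2$. By Proposition 3.1, for every $\omega$,
$$\mathbb E_\Gamma\|\nu1_\Gamma(U-S)U^m-\Psi_\Gamma\|_{\ell^1}\le C(uN^{-\kappa}+u^2)\log^2N.\tag{4.5}$$

Now condition on $\Gamma$ and on all variables outside $I(\Gamma)$. This fixes $\widetilde U$ and $\widetilde\nu$. For the selected patches $G$, the vectors $\zeta_G=\widetilde\nu1_G(U-S)$ are independent and centred, and $\|\zeta_G\|_{\ell^1}\le2\widetilde\nu(G)$. Proposition 3.1 gives $\widetilde\nu(G)\le\nu(G)\le N^{-\kappa}$, so $\sum_G\widetilde\nu(G)^2\le N^{-\kappa}$.

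Since $\widetilde U^m\le U^m$, the matrix $\widetilde U^m$ is flat with overwhelming probability. Its flatness depends only on the conditioned variables. When it is flat, fix $M,E,R$ for it as in Definition 4.3. Then
$$\Big\|\sum_G\zeta_GE\Big\|_{\ell^1}\le2N^{-\kappa/2}.$$
The Hilbert norm $(\sum_y|f(y)|^2/R(y))^{1/2}$ dominates the $\ell^1$ norm, and $\zeta_GM$ has Hilbert norm at most $2\widetilde\nu(G)N^{\kappa/20}$. By (4.2),
$$\Pr\Big(\Big\|\sum_G\zeta_GM\Big\|_{\ell^1}\ge N^{-\kappa/3}\Big)\le2\exp\big(-N^{7\kappa/30}/8\big).$$

Thus $\|\Psi_\Gamma\|_{\ell^1}\le2N^{-\kappa/3}$ with overwhelming probability in $(\omega,\Gamma)$. This norm never exceeds $2$, so Markov's inequality gives $\mathbb E_\Gamma\|\Psi_\Gamma\|_{\ell^1}\le3N^{-\kappa/3}$ with overwhelming probability in $\omega$. Together with (4.4) and (4.5), this proves (4.3).

For the second estimate, take $\nu=\widetilde\nu=S^{m+i}(x,\cdot)$ and replace the last factor $U^m$ by $U^{j-1-i}\varphi$. The proof of (4.5) is unchanged. The summands are now the scalars $\zeta_G\widetilde U^{j-1-i}\varphi$. They are bounded by $2\widetilde\nu(G)$, and (4.2) applies directly. ∎

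## 5. Spectral picture for the averaged operator

Fix a realization $T=T_*+v\in\mathcal N$. From now on, unnumbered constants may depend on $T$. All maps $T_\omega$ of Section 2.2 lie within $C\delta$ of $T$ in the $C^r$ norm. Hence Assumptions 2.5 hold, with one value of $D_*$, for all large $N$.

Let $\bar L$ be the average of the transfer operators of the maps $T_\omega$, so that $S=P\bar LP$. We quote the stability theorem that we need.

**Theorem 5.1** ([GL, Sections 2 and 7]). *Let $\varrho\in(\theta^{1/2},1)$ not be the modulus of a resonance of $T$. Fix small disjoint discs around the resonances $z$ with $|z|>\varrho$. Let $\bar L$ be an average of transfer operators of maps at $C^3$ distance $O(\delta)$ from $T$.*

*For small $\delta$, the spectral projector $\bar\Pi_z$ of $\bar L$ on $\mathcal B$ for each disc is well defined, and has the same rank as the projector $\Pi_z$ of $L$. With $\bar\Pi=\sum_z\bar\Pi_z$,*
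$$\|\bar\Pi_z-\Pi_z\|_{\mathcal B\to\mathcal B_w}\le C\delta^c,\qquad\|\bar L^n(I-\bar\Pi)\|_{\mathcal B}\le C\varrho^n.$$
*Moreover $\|\bar L-L\|_{\mathcal B\to\mathcal B_w}\le C\delta$ and $\|\bar L\|_{\mathcal B_w}\le C$.*

Choose $\varrho<\theta^{1/3}$. Let $n_*$ be the rank of $\bar\Pi$, and let $q$ be the characteristic polynomial of $\bar L$ on the range of $\bar\Pi$. The degree and the coefficients of $q$ are bounded independently of $N$.

**Lemma 5.2.** *For large $N$:*

1. *The roots of $q$ in the disc around $z$ lie within $N^{-c}$ of $z$.*
2. *$\bar L$ has the same nonzero eigenvalues and generalized eigenspaces on $L^1$ and on $\mathcal B$. The corresponding projectors agree on smooth functions.*
3. *On $L^1$, $\|S-\bar L\|\le CN^{-1/2}$ and $\|\bar L^{n_1}q(\bar L)\|\le C/N$.*
4. *Assumptions 4.1 hold.*
5. *There is $n_2\le C\log N$ such that $\|\bar L^{n_2}f\|_{L^1}\le N^{-1}\|f\|_{L^1}$ whenever $\int f=0$.*

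*Proof.* The projector $\bar\Pi_z$ maps the range of $\Pi_z$ bijectively onto its own range. Write an eigenvector with eigenvalue $z'$ as $\bar\Pi_zf$, where $f=\Pi_zf$ has norm one. Since $(L-z)^{n_*}f=0$,
$$(z'-z)^{n_*}\bar\Pi_zf=(\bar L-z)^{n_*}(\bar\Pi_zf-f)+\big((\bar L-z)^{n_*}-(L-z)^{n_*}\big)f.$$
The right-hand side is $O(\delta^c)$ in $\mathcal B_w$, while $\|\bar\Pi_zf\|_{\mathcal B_w}$ is bounded below. This proves (1).

Near any point $x$, some bump $\psi_{p_0}$ is identically $1$. Integrating first in $\omega_{p_0}$ shows that $\bar L$ has the kernel
$$K(x,y)=\mathbb E\,g_a\Big(y-F(x)-a\sum_{p\ne p_0}\omega_p\psi_p(x)\Big),\qquad g_a=a^{-d}g(\cdot/a).$$
It vanishes unless $d(y,F(x))\le Ca$, and its derivatives of order $l\le3$ are $O(a^{-d-l})$. Hence $\bar L$ is compact on $L^1$ and maps both $L^1$ and $\mathcal B$ into $C^2$, which gives (2). Averaging $K$ over cells in both variables gives $\|S-\bar L\|\le Ch/a\le CN^{-1/2}$.

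The kernel bounds also give $\|\bar L\|_{L^1\to\mathcal B}\le Ca^{-d-2}$ and $\|\bar L\|_{\mathcal B\to L^1}\le Ca^{-d-1}$. For $k\ge2$ we can therefore write, on $L^1$,
$$\bar L^k=\bar L^{k-1}\bar\Pi\bar L+E_k,\qquad\|E_k\|\le CN^{d+2}\varrho^k.\tag{5.1}$$
The first term has rank at most $n_*$ and is annihilated by $q(\bar L)$. Since $\varrho^{n_1}\le N^{-d-3}$, this proves (3).

It follows that $S^{n_1}=A+E$, where $A$ has rank at most $n_*$ and $\|E\|\le N^{-1/3}$. Raising to the power $3d$ gives $S^{m_1}=A'+E^{3d}$, where $A'$ has rank at most $3dn_*$ and $\|A'\|\le2$. Among the rows of $A'$, choose a basis of their span of maximal volume. By Cramer's rule, every row is a combination of these with coefficients of modulus at most one. Hence
$$\sum_y\max_x|A'(x,y)|\le6dn_*.$$
The entries of $E^{3d}$ have modulus at most $N^{-d}$. So $R_0$ has bounded mass, which proves (4).

Finally, apply (5.1) with a new value of $\varrho$, larger than the moduli of all resonances except $1$. The projector $\bar\Pi$ then has rank one. Since $\bar L$ preserves integrals, the kernel of $\bar\Pi$ consists of the elements of integral zero. This proves (5). ∎

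## 6. Proof of the main theorem

Assumptions 2.5 and 4.1 depend only on the frozen levels of $v$. For each integer $D_*$, apply Theorem 4.2 conditionally on those levels, taking for $\varphi$ the cell averages of $e_\xi$, for all $|\xi|\le N$. The probability that the assumptions hold and some conclusion fails is summable in $N$.

We now use the Borel–Cantelli lemma and Lemma 5.2(3),(4). Almost surely on the event $T\in\mathcal N$, the following estimates for operators on $L^1$ hold for all large $N$, all $0\le j\le\log^2N$, all $|\xi|\le N$ and all $\chi\in L^1$:
$$\|U^{2m+j}-U^m\bar L^jU^m\|\le2N^{-c_0},\tag{6.1}$$
$$\Big|\int e_\xi\,(U^j-\bar L^j)\bar L^m\chi\Big|\le2N^{-c_0}\|\chi\|_{L^1}.\tag{6.2}$$
The rest of the argument is deterministic.

*Mixing.* By (6.1) and Lemma 5.2(5), the operator $U^{2m+n_2}$ has norm at most $3N^{-c_0}$ on functions of integral zero. Since $2m+n_2\le C\log N$, iteration proves assertion (1).

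*Location of the eigenvalues.* Put $n=2m+n_1$. Then $n\le C_2\log N$ with $C_2$ structural. Define
$$\rho_0=\max\big(\theta^{1/3},e^{-c_0/(9C_2)}\big),\qquad\Theta=N^{c_0/8},\qquad Q(w)=w^nq(w).$$
The number $\rho_0$ is structural, and $n\rho_0^{-n}=o(\Theta)$. By (6.1) and Lemma 5.2(3),
$$\|Q(V)\|\le CN^{-c_0}\qquad\text{for }V=U\text{ and }V=\bar L.\tag{6.3}$$
An eigenvalue $w$ of $U$ with $|w|\ge\rho_0$ therefore satisfies $|q(w)|\le\Theta N^{-c_0}$. By Lemma 5.2(1), it lies within $N^{-c}$ of a resonance.

*Approximation of the projectors.* Fix a resonance $z$ with $|z|>\rho_0$. Take a small fixed circle $\mathcal C$ around $z$, lying in $\{\rho_0<|w|<1/\rho_0\}$, whose closed disc contains no other resonance. For $w\in\mathcal C$ we have $|Q(w)|^{-1}\le\Theta$. The moduli of the coefficients of
$$Q_w(t)=\frac{Q(w)-Q(t)}{w-t}$$
have sum at most $\Theta$. By (6.3), for both choices of $V$,
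$$(w-V)^{-1}=Q_w(V)\big(Q(w)-Q(V)\big)^{-1}=\frac{Q_w(V)}{Q(w)}+O(\Theta^3N^{-c_0}).$$
For $0\le l\le2m$, integration gives
$$\Pi^{(l)}(V):=\frac1{2\pi i}\oint_{\mathcal C}w^{-l}(w-V)^{-1}\,dw=p_l(V)+O(\Theta^4N^{-c_0}).\tag{6.4}$$
The polynomial $p_l$ is the same for $U$ and for $\bar L$. Its degree is less than $n+n_*$, and the moduli of its coefficients have sum at most $\Theta^3$. The spectral projector of $V$ for $\mathcal C$ is $\Pi^{(0)}(V)=V^l\Pi^{(l)}(V)$.

*Upper bound on the multiplicity.* From (6.4) and (6.1),
$$\Pi^{(0)}(U)=U^{2m}\Pi^{(2m)}(U)=U^m\Pi^{(2m)}(\bar L)U^m+O(N^{-c_0/2}).$$
An operator at distance less than one from a projector is injective on the range of that projector. Hence
$$\operatorname{rank}\Pi^{(0)}(U)\le\operatorname{rank}\Pi^{(2m)}(\bar L)=\operatorname{rank}\Pi_z.$$

*Convergence of the eigenspaces.* Smooth functions are dense in $\mathcal B$ and $\Pi_z$ has finite rank. So every resonant state for $z$ has the form $f=\Pi_zf_0$, with $f_0$ smooth. Put
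$$\chi=\Pi^{(m)}(\bar L)f_0,\qquad\bar f=\bar\Pi_zf_0=\bar L^m\chi,\qquad f_N=\Pi^{(0)}(U)\bar f.$$
We have $\|\chi\|_{L^1}\le C\Theta^3$ and $\bar f=\Pi^{(0)}(\bar L)\bar f$. By (6.4) and (6.2),
$$\Big|\int e_\xi(f_N-\bar f)\Big|\le C\Theta^7N^{-c_0}=CN^{-c_0/8}\qquad(|\xi|\le N).$$
Theorem 5.1 gives $\|\bar f-f\|_{\mathcal B_w}\le CN^{-c}$. Therefore
$$|\langle f_N-f,e_\xi\rangle|\le CN^{-c}(1+|\xi|)^2$$
for $|\xi|\le N$. The same bound holds for $|\xi|>N$, because $\|f_N\|_{L^1}\le C\Theta^6\le N$ and $f\in(C^1)^*$. Summing over $\xi$ gives $\|f_N-f\|_{H^{-d-2}}=O(N^{-c})$.

Apply this to a basis of resonant states. The approximating step functions are linearly independent for large $N$, so $\operatorname{rank}\Pi^{(0)}(U)\ge\operatorname{rank}\Pi_z$. The multiplicities are therefore equal. Together with the location of the eigenvalues, this proves assertions (2) and (3). ∎

## 7. Examples

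Let $A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, and let $F_i$, $i\in\mathbb Z$, be the Fibonacci numbers. We use the identities
$$A^j(1,0)=(F_{2j+1},F_{2j}),\qquad A^n-A^{-n}=F_{2n}B,\quad\text{where }B=A-A^{-1}.$$
In this section $N=F_{2n}$, so that $A^{2n}\equiv I\pmod N$.

### 7.1. The cat map

The only resonance of $A$ is $1$. Rings of Ulam eigenvalues have been observed numerically for this map [YYSL]. The following computation is of the kind used by Chung, Diaconis and Graham [CDG] for the doubling walk modulo $2^n-1$. See [DM] for mixing times of such walks with hyperbolic matrices.

**Proposition 7.1.** *On the standard square grids, every point of the unit circle is a limit of eigenvalues of the Ulam matrices of $A$.*

*Proof.* Index the cells by $(\mathbb Z/N)^2$. The image of the unit square meets the squares with corners $(0,0),(1,0),(1,1),(2,1)$ in equal areas. The Ulam chain is therefore
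$$x\mapsto Ax+b_1(1,0)+b_2(1,1),$$
with independent fair bits $b_1,b_2$. Its matrix sends the character of frequency $\xi$ to a multiple of the character of frequency $A\xi$. The factor has modulus $|\cos(\pi\xi_1/N)\cos(\pi(\xi_1+\xi_2)/N)|$.

For $n\ge2$, the frequency $(1,0)$ has period exactly $2n$ modulo $N$. Indeed, $F_{2n}\mid F_{2j}$ requires $n\mid j$, and $F_{2n+1}\not\equiv1\pmod N$. Hence all $2n$-th roots of a number $w_n$ are eigenvalues. Multiplying the factors over $-n\le j<n$ gives
$$|w_n|=\prod_{i=1}^{2n-1}\cos^2(\pi F_i/F_{2n}).$$
The last ratio $F_i/F_{2n}$ lies in $[3/5,2/3]$. The others are at most $2/5$ and decay geometrically in $2n-i$. Thus $|w_n|$ is bounded away from zero. The $2n$ eigenvalues are equally spaced on a circle of radius $1-O(1/\log N)$. ∎

### 7.2. Maps with resonances in the annulus

The radius $\rho_0$ in Theorem 2.4 is the same throughout a $C^1$ neighbourhood. The next result shows that the corresponding annulus does contain nontrivial resonances of some maps in that neighbourhood.

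**Proposition 7.2.** *For every $\rho<1$, every $C^1$ neighbourhood of $A$ contains a smooth map with a resonance $z\ne1$ of modulus greater than $\rho$.*

*Proof.* Take $G=A+f$, with $f$ smooth, periodic and $C^1$ small, such that two periodic orbits of $G$ have different unstable exponents. Its SRB measure $\mu$ is then not the measure of maximal entropy [KH, Chapter 20]. Let $H$ be the conjugacy satisfying $HG=AH$, with $H-\mathrm{id}$ periodic. The $A$-invariant measure $(BH)_*\mu$ has smaller entropy than Lebesgue measure. Hence there is $\xi\in\mathbb Z^2\setminus\{0\}$ such that
$$w=\int e(B\xi\cdot H)\,d\mu\ne0.$$

The maps $T_n(x)=Ax+f(Nx)/N$ are $C^1$ close to $A$, uniformly in $n$. Let $L$ be the transfer operator of $G$. Using lifts, define
$$g_n(y)=e\big(\xi\cdot(G^{2n}y-y)/N\big),\qquad M_n\phi=L^{2n}(g_n\phi).$$
The function $g_n$ is periodic, and the substitution $y=Nx$ gives
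$$\int(e_\xi\circ T_n^{2nj})\,e_{-\xi}\,dx=\int M_n^j1\,dy.\tag{7.1}$$

Write $y_i=G^iy$. Solving the recursion $y_{i+1}=Ay_i+f(y_i)$ forwards and backwards from time $n$ gives
$$\xi\cdot(y_{2n}-y_0)/N=B\xi\cdot y_n+\sum_{i=0}^{2n-1}t_i\cdot f(y_i),\qquad|t_i|\le C2^{-|i-n|},$$
with constant vectors $t_i$. Thus $M_n$ is a product of operators $\phi\mapsto L(u_i\phi)$, where $\|u_i-1\|_{C^2}\le C2^{-|i-n|}$. Since $L$ is power bounded, all partial products are uniformly bounded on $\mathcal B$. Replacing $u_i$ by $1$ for $|i-n|>n/2$ changes $M_n$ by $o(1)$.

The powers of $L$ converge to $\Pi_1:\phi\mapsto\mu\int\phi$. It follows that $M_n=(\int g_n\,d\mu)\Pi_1+o(1)$. The conjugacy gives $g_n=e(B\xi\cdot H\circ G^n)+O(1/N)$. Hence $M_n\to w\Pi_1$ in operator norm.

For large $n$, the operator $M_n$ therefore has a simple dominant eigenvalue close to $w$, with projector close to $\Pi_1$. So (7.1) is not $O((|w|/2)^j)$ as $j\to\infty$. On the other hand, $e_{-\xi}$ has integral zero. If $T_n$ had no resonance other than $1$ of modulus greater than $\rho$, then (7.1) would be $O(\rho_1^{2nj})$ for a fixed $\rho_1<1$ exceeding both $\rho$ and the essential spectral radius. This is impossible for large $n$. ∎

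By Theorem 5.1 such a resonance persists on a $C^r$-open set. Theorem 2.4 shows that the Ulam method computes it for almost every map in that set.

## 8. Final remarks

Near the unit circle, the question of [BKL] has a definite answer. Spurious eigenvalues can accumulate on the whole circle, but for almost every map they are eventually absent from a fixed annulus, where the Ulam method finds the resonances with their correct multiplicities.

The radius $\rho_0$ given by the proof is close to $1$ and tends to $1$ as $r$ grows. We make no claim about the spectrum inside that radius, or about almost every $C^\infty$ map. Volume-preserving maps form a null set for Definition 2.3, so they would require a different family of perturbations. Finally, the theorem does not say how large $N$ must be for a given map, so it does not by itself certify an individual computation.
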